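\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ov}{\overline}

\title{Finite rank in dynamics and M\"obius disjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Sarnak's conjecture, with ordinary averages, for every topological dynamical system whose invariant measures are countable convex combinations of measures that either:
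\begin{itemize}
\item[a.] have singular spectrum, or
\item[b.] are ergodic of finite rank.
\end{itemize}
Case a.\ contains the rigid systems of Kanigowski, Lema\'nczyk and Radziwi\l\l, and follows quickly from the recent two-point Chowla theorem of OpenAI. Case b.\ is new. It combines that theorem with a bound on the number of prime powers of a finite rank automorphism that can correlate with a single system. As a consequence, Sarnak's conjecture holds for every interval exchange transformation, every subshift of linear complexity, and every uniquely ergodic model of a finite rank automorphism. We also obtain a consequence for sign patterns of the Liouville function.
\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be a homeomorphism of a compact metric space $X$, and let $\mu$ be the M\"obius function. The system $(X,T)$ is \emph{M\"obius disjoint} if
\begin{equation}\label{sar}
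\lim_{N\to\infty}\frac1N\sum_{n\le N}F(T^nx)\mu(n)=0
\end{equation}
for every $F\in C(X)$ and every $x\in X$. Sarnak \cite{Sa} conjectured that all systems of zero entropy have this property.

Write $M(X,T)$ for the set of invariant Borel probability measures and $M^e(X,T)$ for the set of ergodic ones. Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite[Theorem 1.1]{KLR} proved \eqref{sar} when every $\nu\in M(X,T)$ is rigid, either along a sequence $(q_n)$ with $\sum_{p\mid q_n}1/p$ bounded, or at a polynomial rate on a linearly dense subset of $C(X)$. When $M^e(X,T)$ is countable, they need this only for the ergodic measures \cite[Theorem 1.2]{KLR}.

We say that $\nu$ has \emph{singular spectrum} if the spectral measure of every function in $L^2(\nu)$ is singular with respect to Lebesgue measure. By the Riemann--Lebesgue lemma, both kinds of rigidity force singular spectrum. Our aim is to reach systems that need not be rigid and may have a Lebesgue component in their spectrum.

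A \emph{tower} with base $B$ and height $h$ is a family of pairwise disjoint sets $B,TB,\dots,T^{h-1}B$, called its \emph{levels}. An ergodic automorphism of a non-atomic standard probability space has \emph{finite rank} if there are $r\geq1$ and a sequence of families, each made of at most $r$ pairwise disjoint towers, with the following property: every measurable set is the limit in measure of sets $A_n$, where $A_n$ is a union of levels from the $n$th family. See \cite{Fe97} for a survey.

\begin{Def}\label{def:adm}
A measure $\nu\in M(X,T)$ is \emph{admissible} if it is a finite or countable convex combination of measures $\nu_j\in M(X,T)$, each of which has singular spectrum or is ergodic of finite rank.
\end{Def}

\begin{Th}\label{thm:main}
If every $\nu\in M(X,T)$ is admissible, then $(X,T)$ is M\"obius disjoint.
\end{Th}

With countably many ergodic measures we obtain a stronger conclusion. The strong MOMO property is recalled in Section~\ref{s:count}.

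\begin{Th}\label{thm:mainE}
Suppose that $M^e(X,T)$ is countable and that each of its elements has singular spectrum or finite rank. Then $(X,T)$ has the strong MOMO property. In particular, \eqref{sar} holds uniformly in $x\in X$ for every $F\in C(X)$.
\end{Th}

These statements contain Theorems 1.1 and 1.2 of \cite{KLR}. They should also be compared with later work. In September 2026, OpenAI \cite{OA} proved the two-point Chowla conjecture with ordinary averages; Lichtman \cite{Li} has since given a second proof with a better error term. The closest general results that we know are now the following.
\begin{enumerate}
\item The two-point theorem gives \eqref{sar} when all invariant measures have singular spectrum. This implication was known before \cite{OA}, see \cite{AN,KL}, and we claim no credit for it. It already removes the side conditions of \cite{KLR}.
\item By an argument of Huang, Wang and Ye \cite{HWY}, it also gives \eqref{sar} when all invariant measures have sublinear measure complexity.
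\item Frantzikinakis and Host \cite{FH} proved the \emph{logarithmic} form of \eqref{sar} for all zero entropy systems with countably many ergodic measures.
\end{enumerate}
Our contribution is the finite rank case with ordinary averages. It cannot follow from two-point correlations alone. Indeed, the Rudin--Shapiro sequence has vanishing two-point correlations and generates a uniquely ergodic system of finite rank \cite{Qu}. We do not obtain the ordinary form of (3) for general zero entropy systems.

To use multiplicativity, we start from the idea behind the criterion of Daboussi, K\'atai and Bourgain--Sarnak--Ziegler \cite{Ka,BSZ}, and behind the AOP property of \cite{ALR17}: a correlation of $\mu$ with $T$ produces correlations of $\mu$ with many powers $T^p$. The powers of a finite rank automorphism need not be disjoint. However, by \cite{OA} we only have to consider functions with bounded spectral density. For such a function we prove that only $O(\sqrt P)$ of the powers $T^p$, with $p\in[P,2P]$ prime, can have a correlation of a given size with one ergodic system (Theorem~\ref{thm:erg}). This is the main new result, and its proof does not depend on \cite{OA}.

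We now list some classes for which Sarnak's conjecture follows.

\begin{Cor}\label{c:iet}
Let $T$ be any interval exchange transformation of $[0,1)$. Then \eqref{sar} holds for every $F\in C([0,1])$, uniformly in $x\in[0,1)$.
\end{Cor}

This was proved for almost every interval exchange in \cite[Corollary 1.3]{KLR}, after work on three intervals in \cite{Bo,FM,CE}. Berk \cite{Be} has recently excluded a Lebesgue component for all exchanges of three intervals. For more intervals it is open whether the spectrum is always singular, see \cite[Section 8]{FMZ}.

\begin{Cor}\label{c:sym}
The conclusion of Theorem~\ref{thm:mainE} holds for:
\begin{enumerate}
\item[(a)] every subshift whose number $c(n)$ of words of length $n$ satisfies $\liminf c(n)/n<\infty$, and in particular every primitive substitution subshift;
\item[(b)] every minimal Cantor system of finite topological rank;
\item[(c)] every uniquely ergodic model of a finite rank automorphism, and in particular of a rank one automorphism.
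\end{enumerate}
\end{Cor}

Earlier results with ordinary averages include substitutions of constant length \cite{Mu}, and rank one systems under restrictions on the cutting and stacking parameters \cite{Bo,ALR14,EG}.

Finally, there is an arithmetic consequence for the Liouville function $\lambda$.

\begin{Cor}\label{c:lio}
Let $N_k\to\infty$ be any sequence along which every sign pattern of $\lambda$ has a limiting frequency in $[1,N_k]$. Let $c(n)$ be the number of patterns of length $n$ whose frequency is positive. Then $c(n)/n\to\infty$.
\end{Cor}

Superlinear growth of the number of sign patterns goes back to \cite{FH}. The point here is that it holds with positive frequency along every prescribed sequence of scales.

\section{Admissible points in topological dynamics}

A point $x\in X$ is \emph{quasi-generic for $\nu$ along $(N_k)$} if $\frac1{N_k}\sum_{n\le N_k}\delta_{T^nx}\to\nu$ weakly. We call $x$ \emph{admissible} if all such measures $\nu$ are admissible. As in \cite{KLR}, the main theorem comes from a statement about one orbit. Let $\D$ be the closed unit disc.

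\begin{Th}\label{thm:local}
Let $u:\N\to\D$ be multiplicative, and suppose that
\begin{equation}\label{two}
\lim_{N\to\infty}\frac1N\sum_{n\le N}u(n+j)\ov{u(n)}=0\qquad\text{for every }j\ge1.
\end{equation}
If $x$ is quasi-generic along $(N_k)$ for an admissible measure, then
$$\lim_{k\to\infty}\frac1{N_k}\sum_{n\le N_k}F(T^nx)u(n)=0\qquad\text{for every }F\in C(X).$$
\end{Th}

The proof is in Section~\ref{s:proof}. Hypothesis \eqref{two} is supplied by the following result, which is our only deep arithmetic input. It is at present available as a preprint.

\begin{Th}[OpenAI \cite{OA}]\label{thm:OA}
Let $u_1,u_2:\N\to\D$ be multiplicative. Suppose that, for every Dirichlet character $\chi$,
\begin{equation}\label{unp}
\inf_{|t|\le N}\sum_{p\le N}\frac{1-\operatorname{Re}\big(u_1(p)\ov{\chi(p)}p^{-it}\big)}p\longrightarrow\infty\qquad(N\to\infty).
\end{equation}
Then $\sum_{n\le N}u_1(n+j_1)u_2(n+j_2)=o(N)$ for all distinct $j_1,j_2\ge0$.
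\end{Th}

Both $\mu$ and $\lambda$ satisfy \eqref{unp}, see \cite{MRT}, so both satisfy \eqref{two}. Every sequence of scales has a subsequence along which $x$ is quasi-generic for some measure. Hence \eqref{sar} holds at every admissible point, and Theorem~\ref{thm:main} follows. The same argument applies to any multiplicative $u:\N\to\D$ satisfying \eqref{unp}.

\subsection{Consequences for multiplicative functions}

Extend $u$ by zero to a point of $\D^\Z$. Let $S$ be the shift on $\D^\Z$, and put $\theta(y)=y_0$. The measures for which $u$ is quasi-generic define the \emph{Furstenberg systems} of $u$. Apply Theorem~\ref{thm:local} with $x=u$ and $F=\ov\theta$. Since $\mu^2$ and $\lambda^2$ have positive mean, we get:

\begin{Cor}\label{c:fur}
No Furstenberg system of $\mu$ or of $\lambda$ is admissible.
\end{Cor}

\begin{proof}[Proof of Corollary~\ref{c:lio}]
Along $(N_k)$, the point $\lambda$ is quasi-generic for a measure whose support is a subshift with $c(n)$ words of length $n$. If $\liminf c(n)/n<\infty$, this measure is admissible by Lemma~\ref{l:lin} below. This contradicts Corollary~\ref{c:fur}.
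\end{proof}

\section{Prime powers of finite rank automorphisms and the proof of Theorem~\ref{thm:local}}

\subsection{The main estimate}\label{s:est}

A family $(v_i)$ in a Hilbert space is \emph{$C$-Bessel} if $\|\sum\alpha_iv_i\|^2\le C\sum|\alpha_i|^2$ for all finitely supported $(\alpha_i)$. By duality, this is equivalent to $\sum|\langle v,v_i\rangle|^2\le C\|v\|^2$ for all $v$. Write $U\phi=\phi\circ T$. A function $f\in L^2$ is \emph{flat} if $(U^jf)_{j\in\Z}$ is $1$-Bessel, that is, if its spectral measure is at most Lebesgue measure.

In Sections \ref{s:est}--\ref{s:res} we fix an ergodic finite rank automorphism $T$ of $(X,\nu)$ and a flat Borel function $f$ with $|f|\le1$. The diagonal action on $X^m$ is also denoted by $T$.

\begin{Def}
Let $0<\vep<1$ and $P\ge1$. An \emph{$\vep$-family at scale $P$} consists of an ergodic automorphism $R$ of a standard probability space $(Z,\rho)$, a function $\theta$ with $\|\theta\|_{L^2(\rho)}\le1$, a set $\cP\subset[P,2P]$ of primes, and measurable maps $x_p:Z\to X$ for $p\in\cP$. We require that the law of $x_p$ be absolutely continuous with respect to $\nu$, and that
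$$x_p\circ R=T^p\circ x_p,\qquad\Big|\int\theta\cdot f(x_p)\,d\rho\Big|\ge\vep.$$
\end{Def}

\begin{Th}\label{thm:erg}
There is a constant $C=C(T,f,\vep)$ such that $|\cP|\le C\sqrt P$ for every $\vep$-family at every scale $P$.
\end{Th}

We first show that large families force the orbits of $T$ to return to a tower at prescribed times. We then treat separately the primes that divide all these times and the primes that do not. The use of towers to control joinings of finite rank systems goes back to King \cite{Ki}.

Given an $\vep$-family, choose $|\omega_p|=1$ so that $f_p:=\omega_pf(x_p)$ satisfies $\int\theta f_p\,d\rho\ge\vep$. Call a sequence of sets $A_n$ \emph{almost invariant} if $\nu(A_n\triangle TA_n)\to0$.

\begin{Lemma}\label{l:basic}
\begin{enumerate}
\item[(a)] A $T^p$-invariant probability $\nu'\ll\nu$ satisfies $\nu'\le p\nu$. Moreover, $\nu'(A_n)=\nu(A_n)+o(1)$ for almost invariant $A_n$.
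\item[(b)] If the sets $A_n$ are almost invariant and $\nu(A_n)\to\alpha>0$, then there is $I\subset\cP$ with $|I|\ge\alpha|\cP|/2$ and $\limsup_n\rho(x_p\in A_n\text{ for all }p\in I)>0$.
\item[(c)] For every non-empty $I\subset\cP$ we have $\|\frac1{|I|}\sum_{p\in I}f_p\|\ge\vep$. If $|I|\ge2\vep^{-2}$, then $|\langle f_p,f_q\rangle|\ge\vep^2/2$ for some distinct $p,q\in I$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By ergodicity $\frac1p\sum_{0\le i<p}T^i_*\nu'=\nu$, which gives (a). Thus the random set $\{p:x_p\in A_n\}$ has expected size $(\alpha+o(1))|\cP|$. It has size at least $\alpha|\cP|/2$ with probability at least $\alpha/2-o(1)$, and it takes finitely many values. This gives (b). For (c), integrate the average against $\theta$, and then expand the square of its norm.
\end{proof}

Consider a sequence of towers with bases $B_n$ and heights $h_n$. The \emph{name} of $\phi\in L^2(\nu)$ is the sequence
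$$\phi_n(a)=\frac1{\nu(B_n)}\int_{T^aB_n}\phi\,d\nu\qquad(a\in\Z).$$
We call the towers \emph{fine} if $h_n\to\infty$, $h_n\nu(B_n)\to\beta>0$, and
\begin{equation}\label{fine}
\sum_{0\le a<h_n}\int_{T^aB_n}|\phi-\phi_n(a)|^2\,d\nu\to0\qquad\text{for every }\phi\in L^2(\nu).
\end{equation}
We usually omit $n$, and we write $w$ for the name of $f$. The symbols $o(1)$, $O(\cdot)$ and $\gg$ in Sections \ref{s:est}--\ref{s:res} refer to $n\to\infty$, with all other data fixed. ``With high probability'' means with probability $1-o(1)$. A \emph{passage} is an orbit segment that runs once through a tower, from its base to its top. We will use three facts about fine towers.

\smallskip
\textbf{(T1)} For every finitely supported $v:\Z\to\C$,
$$\sum_{0\le a<h}\Big|\sum_jv(j)w(a+j)\Big|^2\le\frac1{\nu(B)}\sum_j|v(j)|^2.$$
Indeed, the inner sum is the mean of $\sum_jv(j)U^jf$ over $T^aB$. Apply Jensen's inequality, the disjointness of the levels, and flatness.

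\smallskip
\textbf{(T2)} Fix $\phi\in L^2(\nu)$. By \eqref{fine} and Markov's inequality, $\sum_{0\le a<h}|\phi(T^ax)-\phi_n(a)|^2=o(h)$ for all $x\in B$ outside a set of measure $o(1/h)$. If a random point $x$ has law at most a constant times $\nu$, then with high probability the points $T^ax$ with $|a|=O(h)$ avoid this set. So, in an average of $\gg h$ terms taken within one passage of this orbit segment, we may replace $\phi$ by its name with a mean square error $o(1)$.

\smallskip
\textbf{(T3)} If $R$ is ergodic, $\Phi\in L^1$, $L\to\infty$, and $t=t_n$ are arbitrary integers, then $\frac1L\sum_{0\le j<L}\Phi(R^{t+j}z)\to\int\Phi$ in probability. The mean ergodic theorem also gives $\int_{A_n}\phi\,d\nu=\nu(A_n)\int\phi\,d\nu+o(1)$ for $\phi\in L^1(\nu)$ and almost invariant $A_n$, for instance for the union of the levels of a tower.

\subsection{Return times}

\begin{Prop}\label{p:ret}
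Suppose that there are $\vep$-families with $|\cP|$ arbitrarily large, and let $K\ge2$. Then there are fine towers $(B_n,h_n)$, sets $B_n'\subset B_n$, constants $\delta>0$ and $M\ge1$, and integers $0=s_{n,1}<\dots<s_{n,K}\le Mh_n$ such that
\begin{equation}\label{ret}
h_n\nu(B'_n)\to\delta,\qquad T^{s_{n,i}}B'_n\subset B_n\quad(1\le i\le K).
\end{equation}
\end{Prop}

The idea is that $T^p$ and $T^q$ climb the towers at different speeds. While one orbit moves from a tower to the next, the other stays inside a tower, and this restricts where the first orbit can land.

\begin{proof}
\emph{Step 1. The towers.} Take the towers from the definition of finite rank. Pass to a subsequence and discard those whose measure tends to zero. We are left with $r$ towers $(B^i,h^i)$ whose measures converge to positive numbers with sum $1$. They satisfy \eqref{fine}, first for indicator functions and then for all $\phi$ by density. Taking $\phi$ uniformly distributed in $[0,1]$ shows that $\nu(B^i)\to0$. So all these towers are fine. Let $w^i$ be the name of $f$ in the $i$th tower.

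Put $h=\min_ih^i$. We may assume that $h^i/h\to\ell_i\in[1,\infty]$. Call the $i$th tower \emph{short} if $\ell_i<\infty$, and let $\ell$ be the largest finite $\ell_i$. The union $Y$ of the short towers is almost invariant, and its measure has a positive limit.

Consider an orbit segment of length $O(h)$, starting from a random point whose law is at most a constant times $\nu$. With high probability it misses the bases of the towers that are not short, and only $o(h)$ of its points lie outside all the towers. If it starts in $Y$, it therefore follows passages through short towers, separated by gaps of length $o(h)$.

\emph{Step 2. Choice of two primes.} Put $N=rK$. Let $\Sigma$ be the finite set of all non-empty sums of at most $4N\ell+2$ of the finite numbers $\ell_i$, repetitions being allowed. Only finitely many pairs of distinct primes have a ratio of the form $\sigma/\sigma'$ with $\sigma,\sigma'\in\Sigma$. Remove these primes from a sufficiently large $\vep$-family, and apply Lemma~\ref{l:basic}(b) and (c). We obtain distinct primes $p,q$, with $1/2\le p/q\le2$ and $p/q$ not of that form, such that $x=x_p$ and $y=x_q$ satisfy
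$$c:=\langle f(x),f(y)\rangle\ne0,\qquad\rho(x\in Y,\ y\in Y)\gg1$$
along a subsequence. We work on the event $\{x,y\in Y\}$, from which we remove events of probability $o(1)$ when needed. Fix $\eta>0$ such that $100\eta$ is smaller than $1/p$, than $1/q$, and than $|\sigma/p-\sigma'/q|$ for all $\sigma,\sigma'\in\Sigma$. Put $L=\lfloor\eta h\rfloor$.

An \emph{entry time} of $x$ is a number $t\ge0$ such that $pt\in\Z$ and $T^{pt}x$ lies in the base of a short tower. Define the entry times of $y$ in the same way, with $q$ in place of $p$. Call an entry time of $x$ \emph{bad} if it is within $10L$ of an entry time of $y$.

The first $2N$ entry times of $x$ are at most $(2N\ell+o(1))h/p$. Up to that time plus $10L$, the point $y$ has at most $4N\ell+2$ entry times. If two of the first $2N$ entry times of $x$ were bad, their difference would be $(\sigma/p+o(1))h$ and would be within $20L$ of $(\sigma'/q+o(1))h$, for some $\sigma,\sigma'\in\Sigma$. This contradicts the choice of $\eta$. So among them there are $N$ consecutive entry times $t_1<\dots<t_N$, none of which is bad. Let $i_k$ be the tower entered at time $t_k$. We call $(pt_k,i_k)_{k\le N}$ the \emph{record}.

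\emph{Step 3. There are only $O(h)$ records.} Divide time into windows $[jL,(j+1)L)$; only $O(1)$ of them are relevant. Suppose that during a window each of $T^{pt}x$ and $T^{qt}y$ stays within one passage. Suppose also that they start the window on level $a$ of tower $i$ and on level $a'$ of tower $i'$, respectively. By (T2) and (T3),
\begin{equation}\label{compat}
\Big|\frac1L\sum_{0\le t<L}w^i(a+pt)\ov{w^{i'}(a'+qt)}\Big|\ge\frac{|c|}2.
\end{equation}
By (T1), for given $(i,a,i')$ at most $4/(|c|^2L\nu(B^{i'}))=O(1)$ levels $a'$ satisfy \eqref{compat}. The same holds with the roles reversed. Thus either level determines the other up to $A$ choices, with $A$ independent of $n$.

Suppose that $(pt_k,i_k)$ is known, where $k<N$. Then so is $t^*=t_k+h^{i_k}/p$, and $t_{k+1}=t^*+o(h)$. Choose $j$ with $(j+1)L\le t^*<(j+2)L$. Window $j$ lies in the passage of $x$ that begins at $t_k$, and window $j+3$ lies in the passage that begins at $t_{k+1}$. Both windows are within $4L$ of $t_{k+1}$. Since $t_{k+1}$ is not bad, they lie in the same passage of $y$.

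The level of $x$ at time $jL$ is known. This leaves $A$ choices for the level of $y$ at time $jL$, and hence at time $(j+3)L$. So there are at most $A^2$ choices for the level of $x$ at time $(j+3)L$, and that level determines $(pt_{k+1},i_{k+1})$. As $(pt_1,i_1)$ has $O(h)$ possible values, there are $O(h)$ records.

\emph{Step 4. Conclusion.} Some record has probability $\gg1/h$. The law of $x$ is at most $p\nu$, so for this record the set $G=\bigcap_{k\le N}T^{-pt_k}B^{i_k}$ has $\nu(G)\gg1/h$. Some index $i$ occurs at least $K$ times in it, say at $k_1<\dots<k_K$. Take the tower $(B^i,h^i)$, the set $B'=T^{pt_{k_1}}G$, and the integers $s_j=pt_{k_j}-pt_{k_1}$. Finally, pass to a subsequence along which $i$ is constant and $h^i\nu(B')$ converges.
\end{proof}

In the next two subsections we fix towers and return times $s_i=s_{n,i}$ as in Proposition~\ref{p:ret}, with $K=\lceil2\vep^{-4}\rceil$, and we write $\beta=\lim h\nu(B)$. By a diagonal argument we may assume that $s_{n,i}\bmod q$ is eventually constant for every $i$ and every prime $q$. Call $q$ \emph{resonant} if all $K$ of these residues are zero.

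\subsection{Non-resonant primes}

We call a probability measure on $X^m$ \emph{separated} if all its marginals equal $\nu$ and its coordinates $x_1,\dots,x_m$ are almost surely pairwise distinct.

\begin{Lemma}\label{l:bes1}
If $\sigma$ is separated and $T$-invariant, then $(f(x_k))_{k\le m}$ is $4\beta^{-2}$-Bessel in $L^2(\sigma)$.
\end{Lemma}

\begin{proof}
The Bessel inequality is linear in $\sigma$, so we may assume that $\sigma$ is ergodic. With high probability no two coordinates lie on the same level. To see this, apply \eqref{fine} to a bounded injective Borel function $\phi$. On the event that $x_k$ and $x_l$ share a level, $\phi(x_k)-\phi(x_l)$ tends to zero in probability. On the other hand, this difference does not depend on $n$ and is almost surely non-zero for $k\neq l$.

Let $\Phi\in L^2(\sigma)$, $c_k=\int\Phi\cdot f(x_k)\,d\sigma$ and $L=\lfloor h/2\rfloor$. For $z=(x_1,\dots,x_m)$, let $I(z)$ be the set of $k$ such that $x_k$ lies on a level $a_k<L$. Put $v(j)=\Phi(T^jz)/L$ for $0\le j<L$. By (T2) and (T3), with high probability,
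$$\sum_j|v(j)|^2=\frac{\|\Phi\|^2+o(1)}L,\qquad\sum_jv(j)w(a_k+j)=c_k+o(1)\quad(k\in I(z)).$$
Since the $a_k$ are distinct, (T1) gives $\sum_{k\in I(z)}|c_k|^2\le2\beta^{-1}\|\Phi\|^2+o(1)$. Each $k$ belongs to $I(z)$ with probability $\beta/2+o(1)$. Taking expectations, we get $\sum_k|c_k|^2\le4\beta^{-2}\|\Phi\|^2$.
\end{proof}

The same proof for $T^q$ would give a constant that grows with $q$. The return times allow us to avoid this loss. Put $C_0=8\beta^{-2}\delta^{-1}$.

\begin{Lemma}\label{l:bes2}
Let $q$ be non-resonant. Then $T^q$ is ergodic. If $\sigma$ is separated and $T^q$-invariant, then $(f(x_k))_{k\le m}$ is $C_0$-Bessel in $L^2(\sigma)$.
\end{Lemma}

\begin{proof}
Choose $s=s_i$ with $s\equiv b\not\equiv0\pmod q$ for all large $n$. The sets $E=\bigcup_{0\le a<h/2}T^aB'$ are almost invariant, and $\nu(E)\to\delta/2$.

\emph{Claim.} Let $\tau$ be an ergodic $T^q$-invariant probability on $X^d$ whose marginals are absolutely continuous with respect to $\nu$. If $\limsup_n\tau(E^d)>0$, then $\tau$ is $T$-invariant.

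Let $\phi=\phi^{(1)}\otimes\dots\otimes\phi^{(d)}$ with bounded factors, and let $L=\lfloor h/(2q)\rfloor$. If $z\in E^d$, then by \eqref{ret} each coordinate of $T^sz$ lies on the same level as the corresponding coordinate of $z$. By (T2), the averages
$$\frac1L\sum_{0\le j<L}\phi(T^{qj}z)\qquad\text{and}\qquad\frac1L\sum_{0\le j<L}\phi(T^{qj+s}z)$$
differ by $o(1)$ on $E^d$, outside a set of measure $o(1)$. By (T3), they converge in probability to $\int\phi\,d\tau$ and $\int\phi\circ T^b\,d\tau$. So these integrals are equal. Thus $\tau$ is invariant under $T^b$ and $T^q$, and hence under $T$. The claim is proved.

By Lemma~\ref{l:basic}(a), the claim applies with $d=1$ to each of the finitely many $T^q$-ergodic components of $\nu$. Therefore $T^q$ is ergodic.

For the second assertion we may now assume that $\sigma$ is ergodic. Along a subsequence, the probability that $\{k:x_k\in E\}=I$ converges to some $\pi_I$, for every $I\subset\{1,\dots,m\}$. For each $k$ we have $\sum_{I\ni k}\pi_I=\delta/2$. If $I\neq\emptyset$ and $\pi_I>0$, the claim shows that the law of $(x_k)_{k\in I}$ is $T$-invariant, so Lemma~\ref{l:bes1} applies to it. Hence, for $\Phi\in L^2(\sigma)$,
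$$\frac\delta2\sum_k|\langle\Phi,f(x_k)\rangle|^2=\sum_I\pi_I\sum_{k\in I}|\langle\Phi,f(x_k)\rangle|^2\le4\beta^{-2}\|\Phi\|^2.\qedhere$$
\end{proof}

Let $\rho$ be a joining of $T^q$ with another automorphism, with coordinates $(x,y)$. We write $\rho_y$ for the conditional law of $x$ given $y$, and put $J_\rho\phi(y)=\int\phi\,d\rho_y$.

\begin{Lemma}\label{l:join}
Let $q$ be non-resonant, and let $R$ be an ergodic automorphism.
\begin{enumerate}
\item[(a)] If $\rho_1,\rho_2,\dots$ are distinct ergodic joinings of $T^q$ and $R$, then $(J_{\rho_i}f)_i$ is $C_0$-Bessel.
\item[(b)] If $\rho$ is an ergodic joining of $T^q$ and $R$ with $J_\rho f\ne0$, then there is $k\le C_0/\|J_\rho f\|^2$ such that almost every $\rho_y$ is uniform on $k$ points.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Given $y$, choose $x_1,\dots,x_m$ independently, with laws $(\rho_1)_y,\dots,(\rho_m)_y$. The $\rho_i$ are mutually singular, so the law of $(x_1,\dots,x_m)$ is separated. It is also $T^q$-invariant. Apply Lemma~\ref{l:bes2} and take the conditional expectation given $y$.

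(b) The function $\rho_y(\{x\})$ is invariant, and hence constant. So either almost every $\rho_y$ is non-atomic, or almost every $\rho_y$ is uniform on $k$ points. In the first case, take $m$ independent samples from $\rho_y$. In the second case, take $m=k$ and list the atoms in a uniformly random order. In both cases the resulting law is separated and $T^q$-invariant, and $\E(\sum_if(x_i)\mid y)=mJ_\rho f$. Lemma~\ref{l:bes2} gives $m\|J_\rho f\|^2\le C_0$. This rules out the first case and bounds $k$ in the second.
\end{proof}

\begin{Prop}\label{p:non}
For every $\gamma>0$ there is $q_0$ with the following property. If $p,q>q_0$ are distinct non-resonant primes, then every ergodic joining $\rho$ of $T^q$ and $T^p$ satisfies
$$\Big|\int f(x)\ov{f(y)}\,d\rho(x,y)\Big|<\gamma.$$
\end{Prop}

\begin{proof}
Suppose that the integral has modulus at least $\gamma$. Put $J=J_\rho$ and $D=C_0/\gamma^2$. Then $JU^q=U^pJ$ and $\|Jf\|\ge\gamma$. Apply Lemma~\ref{l:join}(b) in both directions. The conditional laws of $x$ given $y$, and of $y$ given $x$, are uniform on $k\le D$ and $l\le D$ points, respectively. We estimate $\sum_{0\le j<q}\|JU^jf\|^2$ in two ways.

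\emph{Upper bound.} For $i\in\Z$ and $0\le j<q$, the operator $U^iJU^j$ corresponds to the ergodic joining $(T^j\times T^{-i})_*\rho$. These joinings are distinct. Otherwise $U^aJ=JU^b$ for some $(a,b)\ne(0,0)$ with $|b|<q$, and then
$$U^{aq}J=JU^{bq}=U^{bp}J.$$
Here $aq\ne bp$, because $p\ne q$. So $Jf$ is fixed by a non-zero power of $U$. But $U^{pm}Jf=JU^{qm}f\to0$ weakly as $m\to\infty$, because $f$ is flat. This forces $Jf=0$, a contradiction.

Put $g^{(j)}=JU^jf$. By Lemma~\ref{l:join}(a), the family $(U^ig^{(j)})_{i,j}$ is $C_0$-Bessel. We test it against the indicator function of $B$, as in the classical proof that rank bounds spectral multiplicity (see \cite{Fe97}). This gives
$$\nu(B)^2\sum_{0\le j<q}\ \sum_{0\le a<h}|g^{(j)}_n(a)|^2\le C_0\,\nu(B).$$
By \eqref{fine} and (T3), $\nu(B)\sum_{0\le a<h}|g^{(j)}_n(a)|^2\to\beta\|g^{(j)}\|^2$. Therefore
\begin{equation}\label{upper}
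\sum_{0\le j<q}\|JU^jf\|^2\le C_0/\beta.
\end{equation}

\emph{Lower bound.} Assume that $q>D^4$. For $m=2,3$ put $\Lambda_m=\int\rho_y^{\otimes m}\,d\nu(y)$, a $T^q$-invariant measure on $X^m$. Its conditional measures over any one coordinate are purely atomic, with at most $lk^{m-1}$ atoms, each of mass at least $1/(lk^{m-1})$. Since $T^q$ is ergodic, every invariant set of positive measure has measure at least $1/(lk^{m-1})$. So $\Lambda_m$ has finitely many ergodic components.

Write $\Lambda_2=\sum_ia_i\sigma_i$, where the components $\sigma_i$ are carried by disjoint sets $Z_i$. Say that $x\sim x'$ if $(x,x')\in Z_i$ for some $i$ such that $\sigma_i$ is $T$-invariant. We show that, for almost every $y$, this is an equivalence relation on the $k$ atoms of $\rho_y$.

It is reflexive because the diagonal measure is one of the $\sigma_i$. It is symmetric because $\Lambda_2$ is symmetric. For transitivity, let $\tau$ be a component of $\Lambda_3$ whose marginals on the coordinates $(1,2)$ and $(2,3)$ are $T$-invariant. All the translates $T^j_*\tau$ have these same two marginals. Hence, over almost every $x_2$, their conditional measures are carried by one set of at most $(kl)^2\le D^4$ points. If $\tau$ were not $T$-invariant, its $q$ translates would be mutually singular, since $q$ is prime. This is impossible for $q>D^4$. So $\tau$ is $T$-invariant, and so is its marginal on $(1,3)$. Transitivity follows.

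Let $\mathcal C$ run over the equivalence classes, of which there are at most $k$. By the Cauchy--Schwarz inequality,
$$\sum_{\sigma_i\ T\text{-invariant}}a_i\int f\otimes\ov f\,d\sigma_i=\int\frac1{k^2}\sum_{\mathcal C}\Big|\sum_{x\in\mathcal C}f(x)\Big|^2d\nu(y)\ge\frac{\|Jf\|^2}k\ge\frac{\gamma^2}D.$$
If $\sigma_i$ is not $T$-invariant, then the measures $T^j_*\sigma_i$, $0\le j<q$, are distinct ergodic self-joinings of $T^q$. Lemma~\ref{l:join}(a) then gives
$$\Big|\sum_{0\le j<q}\int f\otimes\ov f\,d(T^j_*\sigma_i)\Big|\le\sqrt{C_0q}.$$
Since $\|JU^jf\|^2=\sum_ia_i\int f\otimes\ov f\,d(T^j_*\sigma_i)$, we conclude that
$$\sum_{0\le j<q}\|JU^jf\|^2\ge\frac{\gamma^2}Dq-\sqrt{C_0q}.$$
This contradicts \eqref{upper} once $q$ is large in terms of $\gamma$, $\beta$ and $C_0$.
\end{proof}

\subsection{Resonant primes}\label{s:res}

If $p$ divides a return time $s$ of $T$, then $s/p$ is a return time of $T^p$. Differences of these times will produce about $|\cP|^2$ shifts with large correlation, while (T1) allows only $O(P)$ of them.

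\begin{Prop}\label{p:res}
There is a constant $C$ such that every $\vep$-family at scale $P$ that consists of resonant primes satisfies $|\cP|\le C\sqrt P$.
\end{Prop}

\begin{proof}
Put $\eta=\vep^8/(1000M)$. By splitting $[P,2P]$ into $\lceil1/\eta\rceil$ intervals, we may assume that $\cP\subset[P,(1+\eta)P]$. Apply Lemma~\ref{l:basic}(b) to $\bigcup_{0\le a<\eta h}T^aB'$. We get a set $I\subset\cP$ of size $m\ge\eta\delta|\cP|/2$ such that, along a subsequence, with probability $\gg1$,
\begin{equation}\label{event}
x_p(z)\in T^{a_p}B'\quad\text{with }0\le a_p<\eta h,\qquad\text{for all }p\in I.
\end{equation}
It suffices to bound $m$, and we may assume that $m\ge20\vep^{-8}$. Write $\E_p$ for the average over $p\in I$, and put $g=\E_pf_p$. Then $|g|\le1$ and $\|g\|\ge\vep$.

We will use (T2) and (T3) a bounded number of times. So for large $n$ we can fix a point $z$ that satisfies \eqref{event} and all their conclusions. Put $L=\lfloor h/(4P)\rfloor$, and give $\C^L$ the normalized inner product. For $t\in\Z$ define
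$$V_p(t)=\big(f_p(R^{t+j}z)\big)_{L\le j<2L},\qquad V(t)=\E_pV_p(t).$$
These vectors have norm at most $1$. Since $|g|\le1$,
\begin{equation}\label{shift}
\big|\langle V(t),V(t')\rangle-\langle V(t+d),V(t'+d)\rangle\big|\le2|d|/L.
\end{equation}
For large $n$, all the numbers $s_i/p$ with $p\in I$ are integers. Moreover,
\begin{equation}\label{close}
|s/p-s/q|\le\eta Mh/P\le5\eta ML\qquad(0\le s\le Mh,\ p,q\in I).
\end{equation}
So shifting by an amount as in \eqref{close} costs at most $\vep^8/100$ in \eqref{shift}.

Suppose that $|t-s_i/p|\le10\eta ML$. For $L\le j<2L$, the number $a_p+pt-s_i+pj$ lies in $[0,h)$. By \eqref{ret}, it is the level of $T^{p(t+j)}x_p$. Thus (T2) gives, in norm,
\begin{equation}\label{name}
V_p(t)=\omega_p\big(w(a_p+pt-s_i+pj)\big)_{L\le j<2L}+o(1).
\end{equation}
In particular, $V_p(s_i/p)=V_p(0)+o(1)$. Together with (T3), this shows that
$$\langle V(s_i/p),V_p(0)\rangle=\langle g,f_p\rangle+o(1)\qquad(1\le i\le K,\ p\in I).$$
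It follows that
$$\E_p\Big\|\frac1K\sum_{i\le K}V(s_i/p)\Big\|^2\ge\E_p|\langle g,f_p\rangle|^2-o(1)\ge\|g\|^4-o(1)\ge\vep^4-o(1).$$
The diagonal terms contribute at most $1/K\le\vep^4/2$. So there are $i<i'$ with
$$\E_p|\langle V(s_i/p),V(s_{i'}/p)\rangle|\ge\vep^4/2-o(1).$$
Fix $p_0\in I$, and put $s=s_{i'}-s_i$, $t_0=s_i/p_0$ and $t_1=s_{i'}/p_0$. By \eqref{shift} and \eqref{close},
$$\E_p|\langle V(t_0),V(t_0+s/p)\rangle|\ge\vep^4/3.$$
The Cauchy--Schwarz inequality now gives $\E_{p,q}|\langle V(t_0+s/p),V(t_0+s/q)\rangle|\ge\vep^8/9$. Shifting once more, by $s/p_0-s/p$, we get
$$\E_{p,q}|\langle V(t_1),V(t_1+d_{pq})\rangle|\ge\vep^8/10,\qquad\text{where }d_{pq}=s/q-s/p.$$
The terms with $p=q$ contribute at most $1/m\le\vep^8/20$. Hence
\begin{equation}\label{many}
\sum_{p\ne q}|\langle V(t_1),V(t_1+d_{pq})\rangle|^2\ge\frac{\vep^{16}m^2}{400}.
\end{equation}

The integers $d_{pq}$ with $p\ne q$ are pairwise distinct, because the fraction $(p-q)/(pq)$ is in lowest terms. For each $p'\in I$, \eqref{close} gives $|t_1+d_{pq}-s_{i'}/p'|\le10\eta ML$. So \eqref{name} applies to the vectors $V_{p'}(t_1+d_{pq})$, and they start on pairwise distinct levels. By (T1), with $v$ supported on multiples of $p'$,
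$$\sum_{p\ne q}|\langle V(t_1),V_{p'}(t_1+d_{pq})\rangle|^2\le\frac1{L\nu(B)}+o(1)=\frac{4P}\beta+o(1).$$
By convexity, the same bound holds with $V$ in place of $V_{p'}$. Comparing with \eqref{many}, we obtain $m^2\le1600\,\vep^{-16}\beta^{-1}P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
If the sizes of $\vep$-families are bounded, there is nothing to prove. Otherwise Proposition~\ref{p:ret} applies. Take $q_0$ from Proposition~\ref{p:non} with $\gamma=\vep^2/2$, and consider any $\vep$-family. If $p,q\in\cP$ are non-resonant, then $T^p$ and $T^q$ are ergodic, so the law of $(x_q,x_p)$ is an ergodic joining of $T^q$ and $T^p$. By Lemma~\ref{l:basic}(c), $\cP$ contains fewer than $2\vep^{-2}$ non-resonant primes greater than $q_0$. The resonant primes are bounded by Proposition~\ref{p:res}.
\end{proof}

\subsection{Subshifts and interval exchange transformations}

We return to topological systems. The two lemmas below are well known, see for instance \cite{Fe96,CK}. We include proofs because we do not assume minimality.

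\begin{Lemma}\label{l:KR}
Suppose that for infinitely many $n$ there are at most $r$ disjoint Borel towers that cover $X$ modulo every non-atomic ergodic measure. Suppose also that the largest diameter of a level tends to zero. Then there are at most $r$ non-atomic ergodic measures, and each has finite rank.
\end{Lemma}

\begin{proof}
Continuous functions are approximated by functions that are constant on levels, which gives finite rank. Each non-atomic ergodic $\nu$ gives mass at least $1/r$ to one of the towers, and the height of that tower tends to infinity. By (T3) and the condition on diameters, the average of any $F\in C(X)$ along a passage through that tower tends to $\int F\,d\nu$. So distinct measures select distinct towers when $n$ is large.
\end{proof}

\begin{Lemma}\label{l:lin}
A subshift with $\liminf c(n)/n<\infty$ has countably many ergodic measures. Each of them is carried by a periodic orbit or has finite rank. In particular, all its invariant measures are admissible.
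\end{Lemma}

\begin{proof}
There is $C$ such that $c(n+1)-c(n)\le C$ for infinitely many $n$. Fix such an $n$. Let $W(x)$ be the word of length $n$ in $x$ that starts at the coordinate $-\lfloor n/2\rfloor$. Call a word \emph{special} if it has more than one extension to the right. The set $B=\{x:W(x)\text{ is special}\}$ is a union of at most $2C$ cylinders, each given by a special word and the letter that follows it.

On each of these cylinders, the words $W(T^jx)$ are determined up to the first return to $B$. So the return time is constant on the cylinder. A point whose forward orbit avoids $B$ is eventually periodic to the right, and such points are null for every non-atomic invariant measure. The first return towers over the cylinders with finite return time therefore satisfy the hypotheses of Lemma~\ref{l:KR}. Finally, a subshift has countably many periodic orbits, and these have discrete spectrum.
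\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sym}]
Part (a) follows from Lemma~\ref{l:lin} and Theorem~\ref{thm:mainE}; primitive substitutions have $c(n)=O(n)$ by \cite{Qu}. A system as in (b) has no periodic orbits and, by definition, has clopen tower partitions as in Lemma~\ref{l:KR}. So Theorem~\ref{thm:mainE} applies to it. Part (c) is a special case of that theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:iet}]
Take a partition of $[0,1)$ into $k$ half-open intervals that refines the exchanged intervals. Orbits have at most $(k-1)n+1$ itineraries of length $n$ with respect to it. Apply Corollary~\ref{c:sym}(a) to the subshift generated by these itineraries. This gives \eqref{sar}, uniformly in $x$, for every $F$ that is constant on each of the $k$ intervals. Every $F\in C([0,1])$ is a uniform limit of such functions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{s:proof}

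Let $\nu=\sum_j\alpha_j\nu_j$, with $\alpha_j>0$, be the admissible measure. We let $N$ run through $(N_k)$ and pass to subsequences freely. Thus we may assume that $\frac1N\sum_{n\le N}\delta_{(T^nx,S^nu)}$ converges to a measure $\kappa$ on $X\times\D^\Z$. Put $g=\E_\kappa(\ov\theta\mid X)$. For $F\in C(X)$, the averages in the theorem converge to $\int F\ov g\,d\nu$. It is therefore enough to show that $g=0$.

\emph{Reduction to a flat function.} By \eqref{two}, the functions $\theta\circ S^j$ are pairwise orthogonal, and they have norm at most $1$. So $g$ is flat in $L^2(\nu)$, and $|g|\le1$. Suppose that $g\ne0$ in $L^2(\nu_j)$ for some $j$. Since $\alpha_j\nu_j\le\nu$, the spectral measure of $g$ in $L^2(\nu_j)$ is absolutely continuous. Hence $\nu_j$ does not have singular spectrum, and so it is ergodic of finite rank.

Let $X_0$ be the invariant Borel set of $\nu_j$-generic points. The only invariant probability carried by $X_0$ is $\nu_j$, so $\nu|_{X_0}=\alpha\nu_j$ with $0<\alpha\le1$. The function $f=\sqrt\alpha\,g\mathbf 1_{X_0}$ is flat in $L^2(\nu_j)$ and satisfies $|f|\le1$. Moreover,
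$$\gamma:=\int f\otimes\theta\,d\kappa=\sqrt\alpha\int_{X_0}|g|^2\,d\nu>0.$$

\emph{Passage to prime powers.} Fix $0<\vep<1$, and let $C$ be the constant of Theorem~\ref{thm:erg} for $(X,\nu_j,T)$, $f$ and $\vep$. Put $P_i=2(1+\vep)^i$ for $i\geq0$, and let $\cP_i$ be the set of primes in $[P_i,P_{i+1})$. Take a large $Q=P_{i_0}$, and put $\cL=\sum_{p<Q}1/p$. Choose $F\in C(X)$ with $|F|\le1$ and $\|F-f\|_{L^1(\nu)}\le\vep/Q$.

We use the Tur\'an--Kubilius inequality
$$\frac1N\sum_{n\le N}\Big(\sum_{p<Q}\mathbf 1_{p\mid n}-\cL\Big)^2\le\cL+o(1),$$
and the identity $u(pn)=u(p)u(n)$ for $p\nmid n$. They give
$$\Big|\frac1N\sum_{n\le N}F(T^nx)u(n)\Big|\le\frac1{\cL}\sum_{p<Q}\Big|\frac1N\sum_{n\le N/p}F(T^{pn}x)u(n)\Big|+O(\cL^{-1/2})+o(1),$$
with an absolute implied constant. For $p\in\cP_i$, we shorten the inner sum to $n\le N/P_{i+1}$. This changes the corresponding term by at most $\vep/p+o(1)$.

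We may assume that, for each $i<i_0$, the measures
$$\frac{P_{i+1}}N\sum_{n\le N/P_{i+1}}\delta_{(S^nu,\,(T^{pn}x)_{p\in\cP_i})}$$
converge to a probability $\rho_i$ on $\D^\Z\times X^{\cP_i}$. It is invariant under $R=S\times\prod_{p\in\cP_i}T^p$. The law of its coordinate $x_p$ is at most $Q\nu$, so replacing $F(x_p)$ by $f(x_p)$ costs at most $\vep$. Letting $N\to\infty$, we obtain
\begin{equation}\label{TK}
\gamma\le\frac1{\cL}\sum_{i<i_0}\frac1{P_{i+1}}\sum_{p\in\cP_i}\Big|\int\theta\cdot f(x_p)\,d\rho_i\Big|+3\vep+O(\cL^{-1/2}).
\end{equation}

\emph{Conclusion.} Let $\rho$ be an ergodic component of $\rho_i$, and let $p\in\cP_i$. Either $x_p\notin X_0$ almost surely, or $x_p\in X_0$ almost surely. In the first case $f(x_p)=0$. In the second case the law $\nu'$ of $x_p$ satisfies $\frac1p\sum_{0\le a<p}T^a_*\nu'=\nu_j$, so $\nu'\ll\nu_j$. Thus the primes $p\in\cP_i$ with $|\int\theta\cdot f(x_p)\,d\rho|\ge\vep$ form an $\vep$-family at scale $P_i$. By Theorem~\ref{thm:erg},
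$$\sum_{p\in\cP_i}\Big|\int\theta\cdot f(x_p)\,d\rho\Big|\le\vep|\cP_i|+C\sqrt{P_i}.$$
Integrating over the ergodic components gives the same bound for $\rho_i$. Inserting it into \eqref{TK}, we find that
$$\gamma\le4\vep+\frac C{\cL}\sum_{i\ge0}P_i^{-1/2}+O(\cL^{-1/2}).$$
The series converges, and $\cL\to\infty$ as $Q\to\infty$. So $\gamma\le4\vep$ for every $\vep$, which contradicts $\gamma>0$. Hence $g=0$. \qed

\section{Systems with countably many ergodic measures. Proof of Theorem~\ref{thm:mainE}}\label{s:count}

A system $(X,T)$ has the \emph{strong MOMO property} \cite{AKLR} if, for every $F\in C(X)$ and all positive integers $b_1<b_2<\cdots$ with $b_{k+1}-b_k\to\infty$,
$$\lim_{K\to\infty}\frac1{b_K}\sum_{k<K}\ \sup_{x\in X}\Big|\sum_{b_k\le n<b_{k+1}}\mu(n)F(T^nx)\Big|=0.$$
The choice $b_k=k^2$ shows that this property implies uniform convergence in \eqref{sar}. We use the implication (PF2)$\Rightarrow$(PF3) of \cite[Theorem 4.1]{KLR}, which reads as follows.

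\begin{Th}[Kanigowski--Lema\'nczyk--Radziwi\l\l]\label{thm:lift}
Let $\mathcal R$ be a countable family of ergodic automorphisms. Say that an invariant measure is of type $\mathcal R$ if it yields a system isomorphic to a member of $\mathcal R$. Suppose that, in every topological system, \eqref{sar} holds for all continuous $F$ at each point that is quasi-generic only for countable convex combinations of measures of type $\mathcal R$. Then every topological system with countably many ergodic measures, all of type $\mathcal R$, has the strong MOMO property.
\end{Th}

\begin{proof}[Proof of Theorem~\ref{thm:mainE}]
Let $\mathcal R$ be the family of systems $(X,\nu,T)$ with $\nu\in M^e(X,T)$. Singular spectrum and finite rank are invariants of isomorphism. So every point considered in the hypothesis of Theorem~\ref{thm:lift} is admissible. That hypothesis therefore holds by Theorems \ref{thm:local} and~\ref{thm:OA}, and $(X,T)$ has the strong MOMO property.
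\end{proof}

\end{document}
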